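\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Mm}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\pa}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\hn}{\operatorname{hn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pf}{{\bf Proof. }}
\newtheorem{theo}{\indent Theorem}[section]
\newtheorem{lem}[theo]{\indent Lemma}
\newtheorem{cor}[theo]{\indent Corollary}
\newtheorem{df}{\indent Definition}

\begin{document}

\title{\bf On the degree and ergodicity of unitary cocycles\\ over translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
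\maketitle

\begin{abstract}
We lift the linear flows on an arbitrary compact translation surface to a Hermitian vector bundle, using a unitary connection which may have large curvature. We extend Fr\k{a}czek's degree to the resulting cocycles and show that it is quantized in every recurrent direction. In almost every direction it equals the generic Harder--Narasimhan type of the holomorphic bundles which the connection defines along the Teichm\"uller disc. Our main result is a Kerckhoff--Masur--Smillie theorem for connections. Suppose that the rank and the Chern number are coprime, and that one of these holomorphic bundles is stable with dense Narasimhan--Seshadri holonomy. Then in almost every direction the flow on the frame bundle is uniquely ergodic and has continuous spectrum in the fibres. In genus at least two the condition on stability and holonomy is generic.
\end{abstract}

\section{Introduction}

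Let $X$ be a compact translation surface of area one, with flat coordinates $(x,y)$. Let $\Sigma$ be the set of its cone points (one marked point if $X$ is a torus). For $s\in\R$ denote by $S^s_t$ the flow generated by $\partial_x+s\,\partial_y$. By a {\em bundle} we will mean a smooth Hermitian vector bundle over $X$ with a smooth unitary connection $\nabla$ which is flat near $\Sigma$. If $E$ is a bundle of rank $r$, then parallel transport along the orbits gives a cocycle of unitary maps
\[\varphi^{(t)}(p):E_{S^s_tp}\to E_p.\]
It defines a flow $S^s_\varphi$ on the principal $U(r)$--bundle of unitary frames of $E$, which preserves the product of area and Haar measure. The return maps of $S^s_\varphi$ are skew products over interval exchanges with piecewise smooth cocycles. Every smooth unitary cocycle over a circle rotation arises in this way from a torus.

On the torus the theory is governed by the degree, which K.~Fr\k{a}czek introduced in \cite{Fr1} for the group $SU(2)$. He proved that a cocycle of nonzero degree is not ergodic. Using the renormalization of M.~Rychlik \cite{Ry}, he also proved that over the golden rotation the degree lies in $2\pi\Z$. This was extended to other rotations in \cite{Kr,Fr2} and to other groups in \cite{Ka}, and in \cite{HPZ} the degree of an analytic cocycle was identified with its acceleration. R.~Krikorian \cite{Kr} proved that over almost every rotation the reducible, and hence non-ergodic, $SU(2)$--cocycles are dense. Ergodic ones were obtained by L.~H.~Eliasson \cite{El} from infinite sequences of resonances.

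In higher genus S.~Kerckhoff, H.~Masur and J.~Smillie \cite{KMS} proved that the base flow is uniquely ergodic for almost every $s$. D.~Scheglov \cite{Sc} proved weak mixing for typical piecewise constant compact group extensions of typical interval exchanges. F.~Arana-Herrera, J.~Athreya and G.~Forni \cite{AAF} studied circle bundles of constant curvature. We know of no earlier result for connections with non-abelian curvature.

Our purpose is to read the degree and the ergodic behaviour of $S^s_\varphi$ off the holomorphic bundles $E_\tau$ defined by the operators $\nabla_x+\tau\nabla_y$, $\im\tau>0$. The following holds on every translation surface.
\begin{itemize}
\item The degree is quantized in every recurrent direction (Theorem~\ref{values}).
\item For almost every $s$ the degree is the generic Harder--Narasimhan type of $E_\tau$ (Theorem~\ref{HN}).
\item Let $r\geq2$ be coprime to $\deg E$, and let one $E_\tau$ be stable with holonomy dense in $PU(r)$. Then $S^s_\varphi$ is uniquely ergodic for almost every $s$ (Theorem~\ref{main}).
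\end{itemize}
Coprimality is used only to obtain a rate of convergence in Section~\ref{rate}. Without it, and in particular for the trivial $SU(2)$--bundle, our ergodicity result is conditional on such a rate (Theorem~\ref{crit}).

\section{Degree of a cocycle}

Let $V$ be a bundle. We write $\|\cdot\|$ for the $L^2$--norm and $|\cdot|$ for the pointwise norm. On endomorphisms $|\cdot|$ is the Hilbert--Schmidt norm and $|\cdot|_{\op}$ is the operator norm. Integrals over $X$ are taken with respect to area unless a measure is indicated. By $\Ss(V)$ we denote the space of smooth sections which are parallel near $\Sigma$, and by $H^1(V)$ its completion in the norm $\|v\|+\|\nabla v\|$. Put
\[D_\tau=\nabla_x+\tau\nabla_y\quad(\tau\in\C),\qquad K=i[\nabla_x,\nabla_y].\]
Then $K$ is a Hermitian element of $\Ss(\End V)$ and $\int\tr K=2\pi\deg V$.

For fixed $s\in\R$ the operators $U_tv(p)=\varphi^{(t)}(p)v(S^s_tp)$ form a unitary group with generator $D_s$. We use the same letter for the group acting on $\End V$. Set $B_T=\int_0^TU_tK\,dt$. Since $[D_s,\nabla_y]=-iK$, we have
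\begin{equation}\label{der}
\nabla_y(U_Tv)=U_T\nabla_yv+iB_T\,U_Tv
\end{equation}
at every point whose orbit avoids $\Sigma$ up to time $T$. Thus $iB_T$ is the logarithmic derivative of $\varphi^{(T)}$ across the flow. By the Birkhoff theorem on the frame bundle, $B_T/T$ converges almost everywhere and in $L^2$, as $T\to\pm\infty$, to a bounded invariant Hermitian section $\psi_s$.

\begin{df}
{\em We call $\psi_s$ the} degree {\em of the cocycle in the direction $s$. If $\lambda_1\geq\lambda_2\geq\dots$ are its eigenvalues, we put $d_s(k)=\int(\lambda_1+\dots+\lambda_k)$.}
\end{df}

For an $SU(2)$--cocycle over a rotation the eigenvalues are $\pm d(\varphi)$, where $d(\varphi)$ is the degree of \cite{Fr1}.

Let $\tau=s+i\ep$ belong to the upper half-plane $\HH$. Denote by $X_\tau$ the translation surface with the coordinates
\[\tilde x=\sqrt\ep\,x,\qquad \tilde y=(y-sx)/\sqrt\ep.\]
Its horizontal unit segments are orbit segments of $S^s$ of duration $\ep^{-1/2}$. Put
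\[P=D_\tau/\sqrt\ep,\qquad Q=D_{\bar\tau}/\sqrt\ep,\qquad
\Ee_\tau(v)=\ep^{-1}\|D_sv\|^2+\ep\|\nabla_yv\|^2 .\]
So $\Ee_\tau$ is the Dirichlet energy on $X_\tau$. The operator $P=\nabla_{\tilde x}+i\nabla_{\tilde y}$ makes $V$ a holomorphic bundle $V_\tau$ over $X_\tau$. Integration by parts gives
\begin{equation}\label{boch}
\|Pv\|^2=\Ee_\tau(v)-\la Kv,v\pa,\qquad \|Qv\|^2=\Ee_\tau(v)+\la Kv,v\pa .
\end{equation}
We will also use the identity
\begin{equation}\label{cob}
K=B_T/T-D_s\beta_T,\qquad \beta_T=\int_0^T(1-t/T)U_tK\,dt,\qquad |\beta_T|\leq CT.
\end{equation}

\begin{lem}\label{weak}
For every $s$, as $\ep\to0$ and uniformly in $w\in H^1(\End V)$,
\[\Big|\int\tr((K-\psi_s)w)\Big|\leq o(1)\,\big(\|w\|+\Ee_{s+i\ep}(w)^{1/2}\big).\]
\end{lem}

\pf Apply (\ref{cob}) with $T=\ep^{-1/4}$ and integrate by parts. The left side is at most $\|B_T/T-\psi_s\|\,\|w\|+CT\|D_sw\|$, and $\|D_sw\|^2\leq\ep\,\Ee_{s+i\ep}(w)$. $\blacksquare$

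\section{Notation and facts on surfaces and bundles}

Let $\ell(\tau)$ be the length of the shortest saddle connection of $X_\tau$. The function $\log\ell$ is Lipschitz in the hyperbolic metric. A direction $s$ is called {\em recurrent} if $\limsup_{\ep\to0}\ell(s+i\ep)>0$. In such a direction $S^s$ is uniquely ergodic \cite{Ma}. On the torus every irrational direction is recurrent.

By \cite[Theorem 1.1]{CE}, in almost every direction the Teichm\"uller geodesic through $X$ is equidistributed for a probability measure on the stratum. (For the torus this is classical.) Hence for almost every $s$,
\begin{equation}\label{rec}
\lim_{\delta\to0}\ \liminf_{N\to\infty}\frac1N\#\{j\leq N:\ell(s+i4^{-j})\geq\delta\}=1.
\end{equation}
A deep excursion takes a proportionally long time. So (\ref{rec}) implies that $\ell(s+i\ep)\geq\ep^\eta$ for every $\eta>0$ and all small $\ep$.

For $0\leq\ep<\im\tau_0$ let $\omega_\ep$ be the harmonic measure of the line $\im\tau=\ep$ seen from $\tau_0$. We regard it as a measure on $\R$.

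\begin{lem}\label{dens}
Let $Z_\ep\subset Z\subset\R$ be Borel sets. Suppose that for every $s\in Z$ and $\delta>0$ we have $s\in Z_\ep$ for all sufficiently small $\ep$ with $\ell(s+i\ep)\geq\delta$. Then $\limsup_{\ep\to0}\omega_\ep(Z_\ep)=\omega_0(Z)$.
\end{lem}

\pf By (\ref{rec}), for almost every $s\in Z$ the set of $j$ with $s\in Z_{4^{-j}}$ has density one. Integrate this against $\omega_0$, and note that $\omega_\ep\to\omega_0$ in total variation. $\blacksquare$

\vspace{2ex}

We now recall standard facts on bundles; see \cite{AB,Do}. Let $\Pi$ be the orthogonal projection onto a smooth subbundle, whose Chern number we denote by $\deg\Pi$. Put $A=(1-\Pi)(P\Pi)\Pi$ and $A'=(1-\Pi)(Q\Pi)\Pi$. The subbundle is holomorphic if and only if $A=0$. The Chern--Weil formula reads
\begin{equation}\label{CW}
2\pi\deg\Pi=\int\tr(\Pi K)+\tfrac12\|A\|^2-\tfrac12\|A'\|^2,\qquad \Ee_\tau(\Pi)=\|A\|^2+\|A'\|^2 .
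\end{equation}

Let $g$ be an invertible section of $\End V$, smooth on $X_\tau$, and let $a=(D_\tau g)g^{-1}$. The operator $gD_\tau g^{-1}$ determines a unitary connection with curvature
\begin{equation}\label{curv}
K^g=K-\frac1{2\im\tau}\big(D_\tau(a^*)+D_{\bar\tau}a-[a,a^*]\big).
\end{equation}
Donaldson's functional $\Mm_\tau$ on positive sections $h=g^*g$ is determined by
\[\Mm_\tau(1)=0,\qquad \frac d{dt}\Mm_\tau(g_t^*g_t)=2\re\int\tr(K^{g_t}\dot g_tg_t^{-1}).\]
It is convex along geodesics, so that for Hermitian $b$,
\begin{equation}\label{conv}
\Mm_\tau(g^*e^bg)\geq\Mm_\tau(g^*g)+\int\tr(K^gb).
\end{equation}
For $g=e^{-R\Pi/2}$ the forms $A$ and $A'$ of the new connection are $e^{R/2}A$ and $e^{-R/2}A'$. Applying (\ref{CW}) to this connection and integrating in $R$, we get
\begin{equation}\label{test}
\Mm_\tau(e^{-R\Pi})\leq-2\pi R\deg\Pi+\tfrac12e^R\|A\|^2\qquad(R\geq0).
\end{equation}

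Let $\mu_1\geq\dots\geq\mu_r$ be the Harder--Narasimhan slopes of $E_\tau$, repeated according to rank. Put
\[\hn_\tau(k)=2\pi(\mu_1+\dots+\mu_k).\]
Fix a smooth area form $\nu$ of mass one on $X_\tau$. If $E_\tau$ is stable, then by the Narasimhan--Seshadri theorem \cite{NS} there is $g$ such that $K^g\,dx\,dy$ is a constant scalar multiple of $\nu$. The new connection is projectively flat. Its holonomy group in $PU(r)$ will be called the {\em holonomy of $E_\tau$}.

An arbitrary $E_\tau$ can be filtered with stable quotients. Applying the theorem to these quotients and scaling down the extension forms, one obtains for every $\eta>0$ a section $g$ such that
\begin{equation}\label{appr}
K^g\,dx\,dy=\kappa\,\nu,\qquad |\lambda_j(\kappa)-2\pi\mu_j|\leq\eta\ \mbox{ on $X$ for }j=1,\dots,r .
\end{equation}

\section{Possible values of degree}

The next lemma is a form of Masur's criterion \cite{Ma} for bundles; compare also \cite{Tr}. Let $Y_y$ be the unitary group generated by $\nabla_y$. Given $s$, let $G(y,t)$ be the set of points $p$ such that the vertical segment of length $y$ starting at $p$ avoids $\Sigma$ while it flows for time $t$.

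\begin{lem}\label{comb}
Let $T_n\to\infty$, $\tau_n=s+iT_n^{-2}$ and $\ell(\tau_n)\geq\delta>0$. Let $u_n$ be sections of $V$, bounded in $L^2$, such that
\begin{itemize}
\item[(a)] $\sup_{|t|\leq T_n}\|U_tu_n-u_n\|\to0$;
\item[(b)] $\sup_{0\leq y\leq1/T_n}\int_{G(y,\eta T_n)}|Y_yu_n-u_n|^2\to0$ for every $\eta>0$;
\item[(c)] $\|\psi_su_n\|\to0$.
\end{itemize}
Then there are $v_n\in\Ss(V)$ with $\|v_n-u_n\|\to0$ and $\Ee_{\tau_n}(v_n)\to0$. If $V=\End E$ and the $u_n$ are Hermitian, then the $v_n$ can be taken Hermitian, and the oscillation of each eigenvalue of $v_n$ over $X$ tends to zero.
\end{lem}

Note that a fixed invariant section satisfies (a) and (b).

\vspace{1ex}

\pf We work on $X_{\tau_n}$. Assume $\delta\leq1$ and put $\rho=\delta/20$. Cover the surface by the cone squares of half-side $2\rho$ centred at $\Sigma$, and by ordinary squares of half-side $\rho/2$. The centres of the latter form a maximal $\rho/10$--separated set outside the cone squares of half-side $\rho$. All these squares are embedded and their number is bounded. Cut each cone square into rectangles along the horizontal separatrices. These rectangles and the ordinary squares will be called boxes.

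Fix a box $R$. By the definition of $\psi_s$ and bounded convergence, the function
\[e_n=\sup_{|t|\leq T_n}|B_t-t\psi_s|/T_n\]
tends to zero in $L^2(X)$. By (a), (b), (c) and the Fubini theorem, we can choose a vertical segment $I$ crossing the left third of $R$, and a point $q\in I$, with the following properties.
\begin{itemize}
\item The difference between $u_n$ and the horizontally parallel extension of $u_n|_I$ tends to zero in $L^2(R)$.
\item The difference between $u_n|_I$ and the parallel extension of $u_n(q)$ tends to zero in $L^2(I)$.
\item The functions $e_n$ and $|\psi_su_n|$ tend to zero in $L^2(I)$.
\end{itemize}
Let $v_R$ be obtained by transporting $u_n(q)$ along $I$ and then horizontally. Then $\|v_R-u_n\|_{L^2(R)}\to0$, the function $|v_R|$ is a bounded constant, and $\nabla_{\tilde x}v_R=0$. By (\ref{der}), at the point $S^s_tp\in R$ with $p\in I$ we have
\[|\nabla_{\tilde y}v_R|=|B_tv_R|(p)/T_n\leq e_n(p)|v_R|+|\psi_sv_R|(p).\]
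So $\nabla_{\tilde y}v_R\to0$ in $L^2$ on every vertical segment of $R$, uniformly.

Suppose that two boxes $R,R'$ share a rectangle of size bounded below. On it $|v_R-v_{R'}|$ has small oscillation and small $L^2$--norm. Hence it tends to zero uniformly there.

Consider the boxes at a point of $\Sigma$. Two of them which are adjacent along a separatrix both overlap an ordinary square straddling this separatrix. So their sections are $o(1)$--close along it, and hence at the point of $\Sigma$. Change the initial vectors by $o(1)$ so that all the values at this point agree. The estimates above persist, because $|B_t|/T_n$ is bounded. The sections now agree along the separatrices, where they are parallel. They form one Lipschitz section on the cone square.

We thus have a section $v^j$ on the $j$-th square. Take a partition of unity $\chi_j$ with bounded gradients, supported in slightly smaller concentric squares, and put $v_n=\sum\chi_jv^j$. Then $\|v_n-u_n\|\to0$, and
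\[\nabla v_n=\sum\chi_j\nabla v^j+\sum\nabla\chi_j\,(v^j-u_n)\to0\quad\mbox{in }L^2(X_{\tau_n}).\]
On the support of $\chi_j$ the section $v_n$ is uniformly $o(1)$--close to $v^j$. In the Hermitian case each $v^j$ has constant eigenvalues. Since $X$ is connected and the number of squares is bounded, the last assertion follows. Finally, approximate the Lipschitz section $v_n$ by an element of $\Ss(V)$, uniformly and in $H^1$. $\blacksquare$

\begin{theo}\label{values}
Let $E$ be a bundle and $s$ a recurrent direction. Then the eigenvalues of $\psi_s$ are constant almost everywhere. If $\lambda$ is an eigenvalue of multiplicity $m$, then $m\lambda\in2\pi\Z$.

Moreover, let $u$ be a spectral projection of $\psi_s$, and let $\tau_n=s+i\ep_n$ with $\ep_n\to0$ and $\inf\ell(\tau_n)>0$. Then for large $n$ there are projections $\Pi_n\in\Ss(\End E)$ of the same rank as $u$ such that $\Ee_{\tau_n}(\Pi_n)\to0$ and $2\pi\deg\Pi_n=\int\tr(u\psi_s)$.
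\end{theo}

\pf The degree of $\End E$ is $[\psi_s,\cdot\,]$. So Lemma~\ref{comb} applies to the section $\psi_s$, and shows that its eigenvalues are constant. It also applies to $u$, and gives sections $v_n$ whose eigenvalues are uniformly close to $0$ and $1$. Let $\Pi_n$ be the spectral projection of $v_n$ for the eigenvalues near $1$. Then $\Pi_n\to u$ in $L^2$ and $\Ee_{\tau_n}(\Pi_n)\to0$. By (\ref{CW}) and Lemma~\ref{weak},
\[2\pi\deg\Pi_n\to\int\tr(u\psi_s).\]
The numbers $\deg\Pi_n$ are integers, and all the assertions follow. $\blacksquare$

\section{Degree in almost every direction}

We need a version of Kiselman's minimum principle \cite{Ki} for Donaldson's functional. The proof uses the Wiener--Masani factorization \cite{WM} and a computation of Polyakov--Wiegmann type.

A functional $N(h)=\int n_p(h(p))\,dm(p)$ will be called {\em admissible} if $m$ is a finite measure, $n$ is continuous, $n_p(1)=0$, and $g\mapsto n_p(g^*g)$ is plurisubharmonic on $GL(V_p)$. Recall that $\log|\wedge^kg^{\pm1}|_{\op}$ is plurisubharmonic. In particular so is $|\log g^*g|_{\op}$. For admissible $N$ put
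\[\Phi(\tau)=\inf\{\Mm_\tau(h)+N(h):h\in\Ss(\End V),\ h>0\}\in[-\infty,0].\]

\begin{lem}\label{kis}
Let $0<\ep<\im\tau_0$ and $L>0$. If $\Phi(s+i\ep)\leq-L$ for all $s$ in a Borel set $Z$, then $\Phi(\tau_0)\leq-L\,\omega_\ep(Z)$.
\end{lem}

\pf Let $\eta>0$. For fixed $h$ the number $\Mm_\tau(h)$ is continuous in $\tau$. So there are finitely many disjoint compact intervals $I_j$, of total measure at least $\omega_\ep(Z)-\eta$, and Hermitian $b_j\in\Ss(\End V)$ such that
\[\Mm_{s+i\ep}(e^{b_j})+N(e^{b_j})<-L+\eta\quad\mbox{for }s\in I_j.\]
Put $h_s=\exp\sum\chi_j(s)b_j$, where the $\chi_j$ are smooth cutoffs equal to $1$ on $I_j$. If they are supported close enough to the $I_j$, then
\begin{equation}\label{bdry}
\int\big(\Mm_{s+i\ep}(h_s)+N(h_s)\big)\,d\omega_\ep(s)\leq-L\,\omega_\ep(Z)+O(\eta).
\end{equation}

Identify the half-plane $\im\tau>\ep$ with the unit disc by a coordinate $\zeta$ vanishing at $\tau_0$. For each $p\in X$ there is a unique function $g(\cdot,p)$ with values in $GL(V_p)$, holomorphic in the disc and smooth on its closure, such that
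\[g(s+i\ep,p)^*g(s+i\ep,p)=h_s(p),\qquad g(\tau_0,p)>0.\]
It depends smoothly on the data \cite[Theorem 8.1.1]{PS}, and the construction commutes with unitary changes of frame. Therefore $g(\tau)\in\Ss(\End V)$.

We claim that $\tau\mapsto\Mm_\tau(g(\tau)^*g(\tau))$ is subharmonic. For any path $g_t$ write $\xi=\dot g_tg_t^{-1}$, $a=(D_\tau g_t)g_t^{-1}$ and $\re a=(a+a^*)/2$. Then $\dot a=D_\tau\xi+[\xi,a]$, so that
\[\frac d{dt}\|\re a\|^2=\re\int\tr\big(\xi\,(-D_\tau(a^*)-D_\tau a+[a,a^*])\big).\]
Comparing this with (\ref{curv}) and using $D_\tau-D_{\bar\tau}=2i\im\tau\,\nabla_y$, we obtain
\begin{equation}\label{PW}
\frac d{dt}\Big(\Mm_\tau(g_t^*g_t)-\frac{\|\re a\|^2}{\im\tau}\Big)=2\re\int\tr\big(\xi\,(K+i\nabla_ya)\big).
\end{equation}
Join $1$ to $g(\tau_0)$ by the path $g(\tau_0)^t$, and then to $g(\zeta)$ by the path $g(t\zeta)$. Along this path the integrand on the right of (\ref{PW}) is holomorphic in $\tau$. So $\Mm_\tau(g^*g)-\|\re a\|^2/\im\tau$ is harmonic. The functions $\re a$ and $\im\tau$ are harmonic, and $(w,t)\mapsto|w|^2/t$ is convex for $t>0$. This proves the claim.

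The function $N(g(\tau)^*g(\tau))$ is subharmonic as well. Both functions are bounded, because $g^*g=1+O(1/|\tau|)$ in $C^2$ as $\tau\to\infty$. Hence their sum at $\tau_0$ is at most the left side of (\ref{bdry}). Now let $\eta\to0$. $\blacksquare$

\begin{theo}\label{HN}
Let $E$ be a bundle. Among the polygons $\hn_\tau$, $\tau\in\HH$, there is a smallest one $\hn_*$. We have $d_s\geq\hn_*$ for every $s$ and
\[d_s=\hn_*\quad\mbox{for almost every }s.\]
For almost every $s$ we also have $\hn_{s+i\ep}=\hn_*$ for all small $\ep$. The projections onto the Harder--Narasimhan filtration of $E_{s+i\ep}$ then converge in $L^2$ to the corresponding spectral projections of $\psi_s$.
\end{theo}

\pf Let $\Pi$ be the projection onto a term of rank $k$ of the Harder--Narasimhan filtration of $E_{s+i\ep}$. By (\ref{CW}) and Lemma~\ref{weak},
\begin{equation}\label{low}
\hn_{s+i\ep}(k)+\tfrac14\Ee_{s+i\ep}(\Pi)\leq\int\tr(\Pi\psi_s)+o(1)\leq d_s(k)+o(1).
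\end{equation}
Since $d_s$ is concave, it follows that $\hn_{s+i\ep}\leq d_s+o(1)$ for every $s$.

Next fix $\tau_0\in\HH$. We show that $d_s\leq\hn_{\tau_0}$ for almost every $s$. Let $\eta>0$, and let $\mu_j$, $\nu$, $g$, $\kappa$ be as in (\ref{appr}) for $\tau_0$. Write $\lambda^\uparrow_j$ for eigenvalues in increasing order and put
\[N(h)=\int\Big(r\eta\,|\log h|_{\op}-2\pi\sum_j\mu_j\lambda^\uparrow_j(\log h)\Big)d\nu .\]
Summation by parts shows that $N$ is admissible, since $-\sum_{j\leq k}\lambda_j^\uparrow(\log g^*g)=2\log|\wedge^kg^{-1}|_{\op}$ for every invertible matrix $g$. If $h=g^*e^bg$, then the eigenvalues of $b$ and of $\log h$ differ by a bounded amount, and
\[\tr(\kappa b)\geq2\pi\sum_j\mu_j\lambda_j^\uparrow(b)-r\eta|b|_{\op}.\]
So (\ref{conv}) gives $\Phi(\tau_0)>-\infty$.

Fix $k$. Let $Z$ be the set of recurrent $s$ such that $\lambda_k(\psi_s)>\lambda_{k+1}(\psi_s)$ and $d_s(k)\geq\hn_{\tau_0}(k)+3r\eta$. Let $s\in Z$ and $R>0$, and let $\Pi_n$ be given by Theorem~\ref{values} for the top $k$ eigenvalues. By (\ref{test}),
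\[\Mm_{\tau_n}(e^{-R\Pi_n})+N(e^{-R\Pi_n})\leq-R\,d_s(k)+o(1)+R(\hn_{\tau_0}(k)+r\eta)\leq-r\eta R\]
for large $n$. Lemmas~\ref{dens} and~\ref{kis} now give $\Phi(\tau_0)\leq-r\eta R\,\omega_0(Z)$. Since $R$ is arbitrary, $Z$ is a null set.

Letting $\eta\to0$, we see that for almost every $s$ the inequality $d_s\leq\hn_{\tau_0}$ holds at the vertices of $d_s$. By the concavity of $\hn_{\tau_0}$ it holds everywhere.

The values $\hn_\tau(k)$ lie in the discrete set $(2\pi/r!)\Z$. So for almost every $s$ we have $d_s\leq\hn_\tau$ for all $\tau$ simultaneously, and $\hn_{s+i\ep}=d_s$ for small $\ep$. This proves the assertions on the polygons. Finally, (\ref{low}) now gives $\int\tr(\Pi\psi_s)\to d_s(k)$. Since $\lambda_k>\lambda_{k+1}$, this forces the convergence of $\Pi$. $\blacksquare$

\begin{cor}\label{semi}
If $E_\tau$ is semistable for one $\tau$, then $\psi_s$ is the scalar $2\pi\deg E/r$ for almost every $s$. In particular, for an $SU(2)$--connection with one semistable $E_\tau$ the degree vanishes in almost every direction. If no $E_\tau$ is semistable, then $\psi_s$ is non-scalar in every direction. $\blacksquare$
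\end{cor}

\section{Rate of convergence to the degree}\label{rate}

In this section $K^\circ$ and $B_t^\circ$ denote the traceless parts of $K$ and $B_t$.

\begin{theo}\label{decay}
Suppose that $r\geq2$ and $\deg E$ are coprime, that $s$ satisfies (\ref{rec}), and that $\psi_s$ is scalar. Then $\|B^\circ_T\|=O(T^{1-c})$ for some $c>0$.
\end{theo}

\pf Put $k(T)=\sup_{0\leq t\leq T}\|B_t^\circ\|/T$. Then $k(nT)\leq k(T)$ for every natural $n$. Choose $\delta$ so that the set of $j$ with $\ell(s+i4^{-j})\geq\delta$ has lower density greater than $1/2$, and call such $j$ good. We claim that there is $L=2^l\geq2$ such that for all large good $j$ and $T=2^j$,
\begin{equation}\label{alt}
k(T/L)\leq L/T\qquad\mbox{or}\qquad k(LT)\leq(1-1/L)\,k(T/L).
\end{equation}
This implies the theorem. Indeed, for large $N$ the interval $[N/4,N-l]$ contains at least $N/(16l)$ good numbers which are $2l$ apart. Therefore
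\[k(2^N)\leq L2^{-N/4}+C(1-1/L)^{N/(16l)}.\]

Suppose that the claim is false. Then both inequalities in (\ref{alt}) fail along a sequence on which $L\to\infty$ and $T\to\infty$. Put
\[T_0=T/L,\qquad k=k(T_0),\qquad F=B^\circ_{T_0}/T_0 .\]
We check that the sections $F/k$ of $\End E$ satisfy the assumptions of Lemma~\ref{comb}. Condition (c) holds because $\psi_s$ is scalar.

There is $t\leq LT$ such that $W=B^\circ_t/(LT)$ has norm at least $(1-1/L)k$. Cutting $[0,t]$ into intervals of length $T_0$, we get
\[\Big\|W-L^{-2}\sum_{j<m}U_{jT_0}F\Big\|\leq k/L^2\]
for some $m\leq L^2$. Since $\|F\|\leq k$, it follows that $m/L^2\to1$ and $\|F\|/k\to1$. It also follows that the mean $\bar F$ of the vectors $U_{jT_0}F$ satisfies $\|\bar F-W\|=o(k)$. The mean square distance of these vectors from $\bar F$ is $\|F\|^2-\|\bar F\|^2=o(k^2)$. Hence $\|F-U_{-jT_0}W\|=o(k)$ for some $j$. For $|t'|\leq T$ we have
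\[\|U_{t'}W-W\|\leq2\|B^\circ_{|t'|}\|/(LT)\leq2k/L .\]
This proves (a).

Applying (\ref{der}) to $\End E$, we get
\[\nabla_yF=\frac1{T_0}\int_0^{T_0}\big(U_t\nabla_yK^\circ+i[B^\circ_t,U_tK^\circ]\big)\,dt\]
at the points whose orbit avoids $\Sigma$ up to time $T_0$. The right side has norm at most $C+CT_0k$. So if $\eta T\geq T_0$ and $0\leq y\leq1/T$, then the norm of $Y_yF-F$ in $L^2(G(y,\eta T))$ is at most $C/T+Ck/L$. This is $o(k)$ because $k>L/T$, which proves (b).

Lemma~\ref{comb} gives Hermitian sections $v_n$ whose eigenvalues are almost constant. The sum of these eigenvalues tends to $0$ and the sum of their squares tends to $1$. So, along a subsequence, there is a spectral gap bounded below which separates the top $q$ eigenvalues from the others, for a fixed $q$ with $0<q<r$. The corresponding projections $\Pi_n$ have energy tending to zero. By (\ref{CW}) and Lemma~\ref{weak},
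\[\deg\Pi_n\to q\deg E/r .\]
The limit is not an integer, which is a contradiction. $\blacksquare$

\section{Ergodicity and spectrum of $S^s_\varphi$}

We first show that invariant sections in a set of directions of positive measure produce sections which are holomorphic up to a power of $\ep$. The use of boundary values in the direction parameter goes back to G.~Forni \cite{Fo}.

\begin{lem}\label{step1}
Let $V$ be a bundle. Suppose that for every $s$ in a set of positive measure $V$ has a nonzero invariant $L^2$--section, and $\|B_T\|=O(T^{1-c})$ for some $c=c(s)>0$. Then there are
\begin{itemize}
\item a smooth section $f$ with compact support in $X\setminus\Sigma$,
\item numbers $\gamma,b\in(0,1)$ and a compact set $Z'\subset\R$ of positive measure,
\item for all small $\ep$, sections $v=v_{s,\ep}\in H^1(V)$, continuous in $s\in Z'$,
\end{itemize}
such that for $\tau=s+i\ep$,
\begin{equation}\label{quasi}
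\|v\|\leq1,\qquad\la v,f\pa\geq\gamma,\qquad\|Pv\|^2\leq\ep^b .
\end{equation}
\end{lem}

\pf We can find $f$ as above with $\|f\|=1$, a compact set $Z$ of positive measure, and constants $C$ and $c,\gamma\in(0,1)$, such that for all $s\in Z$,
\[\|B_T\|\leq CT^{1-c}\ \ (T\geq1),\qquad\ell(s+i\ep)\geq\ep^{c/8}/C\ \ (\ep\leq1),\qquad\|u_s\|^2\geq4\gamma .\]
Here $u_s$ is the orthogonal projection of $f$ onto the invariant sections. Put $a=c/8$ and
\[\Omega=\{\tau\in\HH:\operatorname{dist}(\re\tau,Z)<\im\tau\}.\]

Cover $X_\tau$, with bounded overlap, by ordinary and cone squares of size comparable to $\ell(\tau)$. The Sobolev inequality applied to $|v|$ on each square gives
\[\|v\|_{L^4}^2\leq C\ell(\tau)^{-1}(\Ee_\tau(v)+\|v\|^2).\]
By (\ref{cob}), for $s\in Z$ we have
\[|\la Kv,v\pa|\leq CT^{-c}\|v\|_{L^4}^2+CT\|v\|\,\|D_sv\|.\]
Take $T=(\im\tau)^{-1/4}$. The energy changes by a bounded factor when $\tau$ moves a bounded hyperbolic distance. Using (\ref{boch}), we obtain
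\begin{equation}\label{form}
|\la Kv,v\pa|\leq C(\im\tau)^a\big(\|Pv\|^2+\|v\|^2\big)\qquad(\tau\in\Omega).
\end{equation}
For $\im\tau\geq1$ this inequality is trivial.

Fix $0<\mu\leq1$ and put
\[q_\tau(v)=\|Pv\|^2+\mu\|v\|^2,\qquad m(\tau)=\mu\sup_{v\in H^1(V)}\big(2\re\la v,f\pa-q_\tau(v)\big).\]
The forms $q_\tau$ are equivalent to the square of the $H^1$--norm, so $m$ is smooth. Also $0<m\leq1$. We estimate $\Delta m$ at a point $\tau_1\in\Omega$. Let $z=-(\tau-\tau_1)/(\tau-\bar\tau_1)$, and let $P$, $Q$ and $q$ refer to $\tau_1$. Then
\[q_\tau(v)=\frac{\|Pv+zQv\|^2}{1-|z|^2}+\mu\|v\|^2
=q(v)+2\re\big(z\la Qv,Pv\pa\big)+|z|^2\big(\|Pv\|^2+\|Qv\|^2\big)+\dots\]
Let $v$ be the maximizer at $\tau_1$, so that $q(v)=\la v,f\pa=m/\mu$. Expanding the inverse of $q_\tau$ to second order, we find that at $z=0$,
\[\frac1\mu\,\partial_z\partial_{\bar z}m=-\|Pv\|^2-\|Qv\|^2+\sup_w\frac{|\la Qv,Pw\pa|^2}{q(w)}+\sup_w\frac{|\la Pv,Qw\pa|^2}{q(w)} .\]
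The first supremum is at most $\|Qv\|^2$. By (\ref{boch}) and (\ref{form}),
\[\|Qw\|^2\leq\big(1+C(\im\tau_1)^a/\mu\big)q(w).\]
So the second supremum is at most $(1+C(\im\tau_1)^a/\mu)\|Pv\|^2$. Since $\mu\|Pv\|^2\leq1$, we conclude that
\[(\im\tau)^2\Delta m\leq C(\im\tau)^a/\mu\quad\mbox{in }\Omega .\]
Hence $m+C'(\im\tau)^a/\mu$ is superharmonic in $\Omega$, for a constant $C'$ independent of $\mu$.

Let $w(\tau)$ be the harmonic measure of $\R\setminus Z$ seen from $\tau$. Outside $\Omega$ we have $w\geq1/2$. So the function
\[\tilde m=\min\big(m+C'(\im\tau)^a/\mu+3w,\ 1\big)\]
is superharmonic in the whole of $\HH$.

If $s\notin Z$, then $\tilde m(s+i\ep)=1$ for small $\ep$. If $s\in Z$, then $\psi_s=0$. Let $\tau_n=s+i\ep_n$ with $\ep_n\to0$ and $\inf\ell(\tau_n)>0$. Lemma~\ref{comb} gives $v_n\to u_s$ with $\Ee_{\tau_n}(v_n)\to0$. By (\ref{boch}) and (\ref{form}), $\|Pv_n\|\to0$. Testing the supremum with $v_n/\mu$, we get
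\[\liminf m(\tau_n)\geq\|u_s\|^2\geq4\gamma.\]
By Lemma~\ref{dens} and the mean value inequality, $\tilde m\geq2\gamma$ everywhere in $\HH$. This holds for every $\mu\in(0,1]$.

Choose a compact set $Z'\subset Z$ of positive measure on which $w(s+i\ep)\to0$ uniformly. Put $b=a/2$ and $\mu=\ep^b$. Then $m(s+i\ep)\geq\gamma$ for $s\in Z'$ and small $\ep$. Let $v_{s,\ep}$ be $\mu$ times the maximizer. Then $\la v_{s,\ep},f\pa=m$ and $q_\tau(v_{s,\ep})=\mu m\leq\mu$, which gives (\ref{quasi}). $\blacksquare$

\vspace{2ex}

We now exclude such sections. We add a trivial bundle to $V$ and place a small weight on the graph of an isomorphism between the two summands. This is a smoothed parabolic structure in the sense of \cite{MS}. An almost holomorphic section of $V$ then spans an almost destabilizing line, whatever its value at the chosen point may be.

\begin{lem}\label{step2}
Suppose that for some $\tau_0$ there is $g_0$ such that $g_0D_{\tau_0}g_0^{-1}$ determines a flat connection $\nabla^0$ on $V$ without nonzero parallel sections. Then the conclusion of Lemma~\ref{step1} cannot hold.
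\end{lem}

\pf Suppose that it holds. Let $n$ be the rank of $V$ and $W=V\oplus\C^n$, with the trivial connection on the second summand. Extend $g_0$ by the identity and $\nabla^0$ trivially. We use a point $p\in\operatorname{supp}f$, small parameters $\sigma$ and $\ep$, and $\rho=\ep^2$. The constants $c,C>0$ below do not depend on $p$, $\sigma$ or $\ep$.

{\em The functional.} Let $z$ be the flat coordinate of $X_{\tau_0}$ centred at $p$, on a disc $B$ of fixed radius. Let $e:\C^n\to V$ be a $\nabla^0$--parallel unitary frame on $B$. The involution $J(v,w)=(ew,e^{-1}v)$ is parallel on $B$, and its fixed space $\Gamma$ is the graph of $e$.

Fix a smooth radial probability density $\theta$ supported in $B$. Let $\theta_\rho\leq C\rho^{-2}$ be a rescaling of it supported in $|z|<\rho$. Let $G$ be the radial function with compact support in $B$ such that $-\Delta G=2\pi(\theta_\rho-\theta)$. Then
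\[|G|\leq C+\log\frac1{\max(|z|,\rho)},\qquad|\nabla G|\leq C/|z| .\]
Since $V$ has no $\nabla^0$--parallel sections, there is a smooth off-diagonal Hermitian section $\beta$ of $\End W$ with
\[-\Delta\beta=2\pi\theta J,\]
where $\Delta$ is the Laplacian of $\nabla^0$ on $X_{\tau_0}$. Its derivatives are bounded uniformly in $p$. Put
\[g=e^{-\sigma GJ/2}\,e^{-\sigma\beta/2}\,g_0 .\]

We compute $K^g$ from (\ref{curv}), with $\nabla^0$ as the initial connection. The terms linear in $\sigma$ give $\frac\sigma2\Delta(GJ+\beta)=-\pi\sigma\theta_\rho J$. The terms containing $|\nabla G|^2$ cancel, because $J$ is parallel and commutes with itself. On $B$ all remaining terms are bounded by
\[C\sigma^2(1+|G|+|\nabla G|)e^{2\sigma|G|}\leq C\sigma^2|z|^{-3/2}.\]
Outside $B$ they are bounded by $C\sigma^2$ relative to a smooth area form. So there is a measure $\nu'$, with $\int(1+|G|)\,d\nu'\leq C$, such that for every Hermitian section $b'$,
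\begin{equation}\label{err}
\Big|\int\tr\big((K^g+\pi\sigma\theta_\rho J)\,b'\big)\Big|\leq\sigma^2\int|b'|_{\op}\,d\nu' .
\end{equation}

On $B$ put $\Lambda=g^{-1}\Gamma=g_0^{-1}e^{\sigma\beta/2}\Gamma$. This is the graph of a map $e_1:\C^n\to V$ for which $e_1$, $e_1^{-1}$ and $\nabla e_1$ are bounded by $C$. Write $h|_\Lambda$ for the compression of $h$ to $\Lambda$, and put
\[N_0(h)=\int\theta_\rho\big(\log\det h|_\Lambda-\tfrac12\log\det h\big),\qquad
N(h)=2\pi\sigma N_0(h)+\sigma^2\int|\log h|_{\op}\,d\nu' .\]
The functional $N$ is admissible. Let $\Phi$ be the corresponding infimum for the bundle $W$.

{\em Lower bound at $\tau_0$.} Write $h=g^*e^{b'}g$. Since $\log\det(e^{b'}|_\Gamma)\geq\tr(b'|_\Gamma)$, we have
\[N_0(h)\geq N_0(g^*g)+\tfrac12\int\theta_\rho\tr(Jb').\]
We also have $|b'|_{\op}\leq|\log h|_{\op}+|\log g^*g|_{\op}$. Combining these inequalities with (\ref{conv}) and (\ref{err}), we see that the terms containing $J$ cancel, and
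\[\Mm_{\tau_0}(h)+N(h)\geq\Mm_{\tau_0}(g^*g)+2\pi\sigma N_0(g^*g)-\sigma^2\int|\log g^*g|_{\op}\,d\nu' .\]
Since $K^{g_0}=0$, inequality (\ref{conv}) gives $\Mm_{\tau_0}(g^*g)\geq\Mm_{\tau_0}(g_0^*g_0)$. Moreover $|\log g^*g|_{\op}\leq C+\sigma|G|$. Therefore
\begin{equation}\label{lower}
\Phi(\tau_0)\geq-C-C\sigma^2\log(1/\ep).
\end{equation}

{\em Upper bound near $Z'$.} Let $s\in Z'$ and $v=v_{s,\ep}$. By (\ref{boch}) and (\ref{quasi}), $\|\nabla v\|^2\leq C/\ep$. Since $\la v,f\pa\geq\gamma$ and $\|v\|\leq1$, we have $|v|\geq c$ on a subset of $\operatorname{supp}f$ of area at least $c$.

For each $p$ put $\bar v_p=\int\theta_\rho\,e^{-1}v\in\C^n$. By the Poincar\'e inequality, the integrals over $p\in\operatorname{supp}f$ of
\[\int\theta_\rho|v-e\bar v_p|^2\qquad\mbox{and}\qquad|v(p)-e(p)\bar v_p|^2\]
are at most $C\rho^2/\ep=C\ep^3$. So for a set of $p$ of area at least $c$, the vector $w=e_1(p)^{-1}e(p)\bar v_p$ satisfies
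\begin{equation}\label{align}
|w|\geq c,\qquad\int\theta_\rho|v-e_1w|^2\leq C\ep^2|w|^2 .
\end{equation}
By the Fubini theorem, one point $p$ has this property for all $s$ in a set $Z''\subset Z'$ of measure at least $c$. We use this $p$. For each $s\in Z''$ we may replace $v$ by a nearby element of $\Ss(V)$.

Let $\Pi$ be the projection onto the line spanned by the section $(v,w)$ of $W$. This section vanishes nowhere, so $\deg\Pi=0$. At $\tau=s+i\ep$ we have
\[\|A\|^2\leq\|Pv\|^2/|w|^2\leq C\ep^b.\]
Take $R=b\log(1/\ep)$. By (\ref{test}), $\Mm_\tau(e^{-R\Pi})\leq C$.

If $\alpha$ is the angle between this line and $\Lambda$, then
\[\det(e^{-R\Pi}|_\Lambda)\leq e^{-R}+\sin^2\alpha,\qquad\sin\alpha\leq|v-e_1w|/|w| .\]
By (\ref{align}) and Jensen's inequality,
\[N_0(e^{-R\Pi})\leq\log(\ep^b+C\ep^2)+R/2\leq C-R/2.\]
Hence, if $\sigma$ is small,
\[\Phi(s+i\ep)\leq C-\pi\sigma R+C\sigma^2R\leq C-\sigma b\log(1/\ep)\qquad(s\in Z'').\]

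Since $\omega_\ep(Z'')\geq c$, Lemma~\ref{kis} gives
\[\Phi(\tau_0)\leq C-c\,\sigma b\log(1/\ep).\]
Fix $\sigma$ small enough and let $\ep\to0$. This contradicts (\ref{lower}). $\blacksquare$

\vspace{2ex}

Lemmas~\ref{step1} and~\ref{step2} give the following criterion, in which there is no topological assumption.

\begin{theo}\label{crit}
Suppose that for one $\tau$ the bundle $V_\tau$ is isomorphic to a flat unitary bundle without nonzero parallel sections. Then for almost every $s$ such that $\|B_T\|=O(T^{1-c})$ for some $c>0$, the bundle $V$ has no nonzero invariant $L^2$--section. $\blacksquare$
\end{theo}

\begin{theo}\label{main}
Let $X$ be a translation surface and $E$ a bundle whose rank $r\geq2$ is coprime to $\deg E$. Suppose that for one $\tau\in\HH$ the bundle $E_\tau$ is stable and its holonomy is dense in $PU(r)$. Then for almost every $s$ the flow $S^s_\varphi$ on the frame bundle is uniquely ergodic, and it has continuous spectrum on the orthocomplement of $L^2(X)$.
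\end{theo}

\pf By Corollary~\ref{semi} and Theorem~\ref{decay}, for almost every $s$ the direction is recurrent, $\psi_s=2\pi\deg E/r$, and $\|B^\circ_T\|=O(T^{1-c})$ for some $c>0$. By the Peter--Weyl theorem, an eigenfunction orthogonal to $L^2(X)$ gives a nonzero section $u$ with $U_tu=e^{i\lambda t}u$. Here $u$ is a section of the bundle $V^\varrho$ associated with a nontrivial irreducible representation $\varrho$ of $U(r)$. There are countably many such $\varrho$, so it suffices to exclude each of them for almost every $s$.

Suppose that $\dim\varrho>1$. The traceless part of $u\otimes u^*$ is a nonzero invariant section of the bundle $V$ of traceless endomorphisms of $V^\varrho$. This bundle is associated with a representation of $PU(r)$, which has no nonzero fixed vector by Schur's lemma. So its curvature is a linear function of $K^\circ$, and $\|B_T\|=O(T^{1-c})$ holds for $V$. The Narasimhan--Seshadri connection of $E_\tau$ makes $V_\tau$ flat. It has no nonzero parallel sections, because the holonomy is dense. By Theorem~\ref{crit}, this case occurs only for a null set of $s$.

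Suppose that $\varrho=\det^m$ with $m\neq0$. Then $V^\varrho$ is a line bundle whose degree is the constant $\psi=2\pi m\deg E\neq0$. Since $S^s$ is ergodic, we may assume that $|u|=1$. Fix a small $t>0$, put $y=t/T$ and let $T\to\infty$. Both $U_TY_yu$ and $Y_yU_Tu$ differ from $e^{i\lambda T}u$ by $o(1)$ in $L^2$. The set $G(y,T)$ has area at least $1-Ct$. On it, by (\ref{der}),
\[Y_yU_Tu=\exp\Big(i\int_0^yY_{y'}B_T\,dy'\Big)\,U_TY_yu ,\]
and the integral tends to $t\psi$ in measure. Hence $e^{it\psi}=1$ for all small $t$, which is impossible.

Thus for almost every $s$ all eigenfunctions belong to $L^2(X)$. In particular $S^s_\varphi$ is ergodic. An ergodic compact group extension of a uniquely ergodic system is uniquely ergodic \cite{Fu}. $\blacksquare$

\vspace{2ex}

The hypothesis of Theorem~\ref{main} involves only the isomorphism class of a single holomorphic bundle, so it imposes no bound on the curvature. In genus at least two it is generic: stable structures form an open dense set \cite{AB}, and so do the projective representations with dense image in the Narasimhan--Seshadri moduli space. On the torus it never holds, since there the holonomy of a stable bundle is finite. For $r=2$ the theorem concerns the $SO(3)$--bundles which do not lift to $SU(2)$. These correspond to $SU(2)$--cocycles over $X\setminus\Sigma$ with monodromy $-\mathrm{Id}$ around one point. We do not know whether, for stable bundles of non-coprime rank and Chern number, the traceless parts of $B_T/T$ tend to zero at a power rate in almost every direction.

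\end{document}
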